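\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\xn}{X^{[n]}}
\newcommand{\jj}{\mathcal J}
\newcommand{\oo}{\mathcal O}
\newcommand{\uu}{\mathcal U}
\newcommand{\zz}{\mathcal Z}
\newcommand{\sg}{\mathfrak S}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SW}{SW}

\title[Quantum cohomology of punctual Hilbert schemes]{Quantum cohomology of punctual Hilbert schemes of symplectic fourfolds}
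\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The rational cohomology ring and the cobordism class of Voisin's Hilbert scheme $\xn$ of a symplectic compact fourfold are blind to the smooth structure of $X$. We show that quantum cohomology is not. We construct tame almost-complex structures on $\xn$ for which the Hilbert--Chow map is pseudo-holomorphic, and we express the counts of embedded curves of genus less than $n$ in a minimal fourfold $X$ through two-point genus zero Gromov--Witten invariants of $\xn$. If $b^+>1$, the quantum cohomology of a single Hilbert scheme with $n\ge c_1^2+2$ therefore determines the Seiberg--Witten invariants of $X$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Voisin attached to every almost-complex compact fourfold $X$ a manifold $\xn$ which resolves the symmetric product $S^nX$ in the same way as the Hilbert scheme of a complex surface does \cite{V1}. She proved that it is symplectic when $X$ is \cite{V2}. One would like to know how much these manifolds remember about $X$. For classical invariants Grivaux gave the answer \cite{G1,G2}: the ring $H^*(\xn,\Q)$ is a function of $H^*(X,\Q)$ and $c_1(X)$, and the cobordism class of $\xn$ is a function of that of $X$. Neither sees anything of the smooth structure.

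The next invariants to examine are the Gromov--Witten invariants. They have been much studied for algebraic surfaces, see for instance \cite{Gra,OP,HLQ}. In particular Hu, Li and Qin \cite{HLQ} found the Seiberg--Witten invariant of the canonical class among the invariants of $X^{[2]}$, for certain surfaces of general type with $c_1^2=1$. For a general symplectic fourfold, the first obstacle is to relate pseudo-holomorphic curves in $\xn$ to curves in $X$ at all. We begin by removing it.

Let $(X,\omega)$ be a connected symplectic compact fourfold and let $n\ge2$. We write $c:\xn\to S^nX$ for the Hilbert--Chow map and $2\delta$ for the class of its exceptional divisor. For $\alpha\in H^2(X)$, the symmetric class $\sum\pr_i^*\alpha$ on $X^n$ induces a class $\alpha^{(n)}$ on $\xn$.

\begin{theorem}\label{thA}
Let $J$ be tamed by $\omega$. There are almost-complex structures on $\xn$ which lift orbifold almost-complex structures on $S^nX$ arbitrarily $C^0$-close to the one induced by $J$. Each of them is tamed by symplectic forms of class $\omega^{(n)}-\lambda\delta$, for all small $\lambda>0$. The deformation class of these forms depends only on that of $\omega$.
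\end{theorem}

These are the cohomology classes of Voisin's forms. We do not compare the two deformation classes. Throughout, $\xn$ carries the one given by Theorem \ref{thA}.

Put $K=-c_1(X)$. Curve classes in $X$ are taken in $H_2(X,\Z)$ modulo torsion, and invariants of $X$ are summed over the integral lifts of a class. We say that a class $A\neq0$ \emph{has genus $g$} if
\[
A^2=K\cdot A=g-1\ge0 .
\]
These are the classes of rigid embedded curves of genus $g\geq1$. Let $N(A)$ be the genus $g$ Gromov--Witten invariant of $X$ in such a class. Let $\langle\,\cdot\,,\cdot\,\rangle_A$ be the two-point genus zero invariant of $\xn$, summed over the classes $\beta$ such that
\begin{equation}\label{beta}
\alpha^{(n)}\cdot\beta=\alpha\cdot A\quad\text{for all }\alpha\in H^2(X,\Q),\qquad \delta\cdot\beta=n+g-1 .
\end{equation}
We use two insertions. The class $P(\alpha)\in H^{2n}(\xn)$ is dual to the cycle of subschemes concentrated at one point of a surface dual to $\alpha$. The class $Q(\alpha_1,\dots,\alpha_r)\in H^{2r}(\xn)$ is induced by $\sum\pr_{j_1}^*\alpha_1\cdots\pr_{j_r}^*\alpha_r$, where the sum is over distinct indices $j_1,\dots,j_r$. Our main result is the following.

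\begin{theorem}\label{thB}
There are rational numbers $a_1=1,a_2,a_3,\dots$, depending only on $n$, with the following property. If $X$ is minimal and $A$ has genus $g<n$, then
\[
\bigl\langle P(\alpha_0),Q(\alpha_1,\dots,\alpha_{n-g})\bigr\rangle_A
=\prod_{i=0}^{n-g}(\alpha_i\cdot A)\times
\begin{cases}
N(A)&\text{if }g\ge2,\\[2pt]
\sum_{k\mid A}a_k\,N(A/k)&\text{if }g=1.
\end{cases}
\]
\end{theorem}

Together with the work of Taubes \cite{Ta} and Ionel--Parker \cite{IP1}, it gives:

\begin{theorem}\label{thC}
Let $X$ be minimal with $b^+>1$, and let $n\ge K^2+2$. The two-point invariants of $\xn$ in Theorem \ref{thB} and the Seiberg--Witten invariants of $X$ determine each other by universal formulae.
\end{theorem}

Thus Grivaux's universality theorem has no quantum analogue. The next statement makes this concrete. In it, no compatibility with the Hilbert--Chow maps is assumed.

\begin{theorem}\label{thD}
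For every $n\ge2$ there are infinitely many symplectic fourfolds homeomorphic to a $K3$ surface whose Hilbert schemes $\xn$ have the same rational cohomology ring and cobordism class, but are pairwise not symplectic deformation equivalent.
\end{theorem}

We do not compute all Gromov--Witten invariants of $\xn$, and we do not determine the diffeomorphism types of the manifolds in Theorem \ref{thD}.

The geometry behind Theorem \ref{thB} is that a pencil of degree $n$ on a curve $C\subset X$ is a line in $S^nC\subset\xn$. For $n=2$ this is Graber's method for counting hyperelliptic curves \cite{Gra}. By Jacobi inversion our insertions select exactly one pencil. This computation is available only when $J$ is integrable near $C$, which cannot be arranged for a curve counted with the sign $-1$. It also says nothing about multiply covered tori. We handle both difficulties by showing that the invariant is a sum of local terms, and that such terms are determined by their values in the integrable case. This strategy comes from Taubes' wall-crossing analysis \cite{Ta} and from the cluster method of Ionel--Parker \cite{IP2} and Doan--Ionel--Walpuski \cite{DIW}. A different link between Taubes' invariant and Hilbert schemes, those of the fibres of a Lefschetz pencil, is due to Donaldson--Smith \cite{DS} and Usher \cite{Us}.

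\section{The symplectic Hilbert scheme}

In this section we prove Theorem \ref{thA}. We first put the almost-complex structure of $X^n$ in a normal form along the diagonals, in the spirit of the straightened structures of \cite{AB}. We then adapt the method by which Varouchas constructs K\"ahler metrics on finite quotients \cite{Va}.

By the Cayley transform, the almost-complex structures tamed by a symplectic form make up a convex open set of tensors. Sums and cut-offs of such structures are understood in this sense.

\subsection{Linearised almost-complex structures}

For a partition $\pi$ of $\{1,\dots,n\}$, let $B_\pi\subset X^n$ be the stratum where $x_i=x_j$ exactly when $i$ and $j$ lie in the same block. Its stabiliser is $\sg_\pi=\prod_{a\in\pi}\sg_a$. For a block $a$, let $b_a$ be the corresponding coordinate of $b\in B_\pi$, and let $T_a\to B_\pi$ be the bundle with fibre $T_{b_a}X$. The normal bundle of $B_\pi$ is
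\[
p:V_\pi=\bigoplus_{|a|\ge2}T_a\otimes R_a\longrightarrow B_\pi,\qquad R_a=\Bigl\{t\in\R^a:\ \sum t_i=0\Bigr\}.
\]
The $\sg_\pi$-modules $R_a$ are absolutely irreducible, nontrivial and pairwise distinct. So an $\sg_n$-invariant almost-complex structure $\jj$ on $X^n$ preserves $TB_\pi$, and acts on $V_\pi$ through complex structures $J_a$ on the bundles $T_a$. All structures $\jj$ below are invariant and tamed by $\omega_n=\sum\pr_i^*\omega$.

\begin{definition}
A \emph{linearisation} of $\jj$ is an $\sg_n$-equivariant choice, for every $\pi$ and every block $a$ with $|a|\ge2$, of a $J_a$-linear connection on $T_a$ and of a smooth family of germs of charts $e_{b,a}:(T_{b_a}X,0)\to(X,b_a)$ tangent to the identity, subject to two conditions.
\begin{enumerate}
\item[(L1)] The tubular map $e_\pi(b,u)=(e_{b,a}(u_i))_{a,\,i\in a}$, which leaves the singleton coordinates unchanged, identifies $\jj$ near $B_\pi$ with the almost-complex structure on $V_\pi$ defined by $\jj|_{B_\pi}$, the $J_a$ and the connections.
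\item[(L2)] If $b'=e_\pi(b,u)\in B_{\pi'}$ is close enough to $B_\pi$ and $a'\subset a$ is a block of $\pi'$ with $|a'|\geq2$, then $e_{b,a}^{-1}\circ e_{b',a'}$ is affine. Its linear part identifies the connection on $T_{a'}$ with the pull-back of the connection on $T_a$.
\end{enumerate}
\end{definition}

Condition (L1) is inherited by nearby strata. Indeed, for $\pi'$ finer than $\pi$ we have a parallel splitting
\begin{equation}\label{split}
V_\pi=V'\oplus V'',\qquad u=u'+u'',
\end{equation}
where $V'$ is the $\sg_{\pi'}$-invariant part. Locally $B_{\pi'}$ is open in $V'$, and $V_\pi$ is the pull-back of $V''$ to $V'$. Hence the data for $\pi'$ prescribed by (L2) satisfy (L1).

\begin{proposition}\label{lin}
Suppose that a linearisation of $\jj_0$ is given near a closed invariant set $F\subset X^n$, possibly empty. There are linearised structures arbitrarily $C^0$-close to $\jj_0$ which agree with the given data near $F$, and with $\jj_0$ outside any prescribed neighbourhood of the big diagonal. The same holds for smooth paths, relative to their ends.
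\end{proposition}

\begin{proof}
We argue by induction on the number $s$ of blocks. Suppose that the structure is linearised on a neighbourhood $O$ of the union of $F$ and of the strata with fewer than $s$ blocks. Choose a smaller neighbourhood $O'\Subset O$. If $\pi$ has $s$ blocks, then $B_\pi\setminus O'$ is compact.

Extend the connections and the charts from a neighbourhood of $B_\pi\cap\overline{O'}$ to $B_\pi$ by an invariant partition of unity. For the charts, take convex combinations of the germs $\exp_{b_a}^{-1}\circ\, e_{b,a}$. The model structure of (L1) agrees with the current one at all points of $B_\pi$, and on a neighbourhood of $B_\pi\cap\overline{O'}$. Interpolate between the two in a thin tube around $B_\pi\setminus O'$, and define the data on the finer strata by (L2). The change tends to zero in $C^0$ with the radius of the tube. The argument is the same with a parameter.
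\end{proof}

Let $Y_\pi=\prod_a(\C^2\otimes R_a)/\sg_a$. Let $\widetilde Y_\pi\to Y_\pi$ be its resolution by the product of the Hilbert schemes of $|a|$ points in $\C^2$ with barycentre $0$. The group $\prod_a GL_2(\C)$ acts on both. A linearisation identifies $S^nX$, near a point of $B_\pi$, with an open subset of the bundle with fibre $Y_\pi$ associated with the $T_a$. We replace the fibre by $\widetilde Y_\pi$, and use the connections to put an almost-complex structure on the total space.

These charts glue. By (L2), the transition from $\pi$ to $\pi'$ splits a subscheme into clusters, recentres them, and applies complex linear maps that depend smoothly on $b'$. It is therefore smooth. The almost-complex structures agree, since they all equal $\jj$ over the dense set of reduced configurations. We obtain a compact almost-complex manifold $(M,\jj)$, a map $c:M\to S^nX$, and an exceptional divisor $E$ of class $2\delta$.

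\begin{remark}
Suppose that $\jj$ is close to $J^{\oplus n}$. By (L2), the complex structures $(e_{b,a})_*J_a$ agree wherever two of them are defined. After an extension around the remaining simple points, they form a relative integrable structure. The points of $M$ are the pairs consisting of a cycle and of a subscheme with that cycle, for the complex structure attached to the cycle. So $M$ is Voisin's Hilbert scheme, in the form recalled in \cite[\S2]{G2}. We write $M=\xn$.
\end{remark}

\subsection{Taming forms}

For a $2$-form $\Omega$ put $\Omega[v]=\Omega(v,\jj v)$. We set $d^cf=-\frac14\,df\circ\jj$, so that $dd^c|z|^2[v]=|v|^2$ on $\C^N$.

The power sums $\sum_{i\in a}u_i^k\in\operatorname{Sym}^k\C^2$, for $2\le k\le|a|$, give an equivariant closed embedding $\iota$ of $Y_\pi$ in a representation. In each chart we get a pseudo-holomorphic map $(p,\iota)$ from $M$ to the total space of the associated vector bundle. We call a function on $S^nX$ \emph{smooth} if it is locally a smooth function of $(p,\iota)$, and we put $\|v\|=|d(p,\iota)v|$ for $v\in TM$.

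Holomorphic maps between complex spaces extend locally to ambient spaces. Hence smoothness does not depend on the chart, and the seminorms $\|\cdot\|$ of different charts are locally equivalent. We patch them into one. Every smooth function $\eta$ satisfies
\begin{equation}\label{levi}
|d\eta(v)|\le C\|v\|,\qquad \bigl|dd^c\eta[v]\bigr|\le C\|v\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $\jj$ be any linearised structure.

\emph{Step 1.} We construct an invariant form $\omega'$, cohomologous to $\omega_n$ and taming $\jj$, such that near each $B_\pi$
\begin{equation}\label{normal}
\omega'=p^*\omega_\pi+dd^c|u|^2 .
\end{equation}
Here $\omega_\pi=\omega'|_{B_\pi}$, and $|u|^2$ is the quadratic form $\omega'[\,\cdot\,]$ on $V_\pi$. By invariance it comes from Hermitian metrics on the $T_a$. In the splitting \eqref{split} we have $|u|^2=|u'|^2+|u''|^2$, and the projection to $V'$ is holomorphic. So \eqref{normal} is inherited by nearby strata, and we can argue by induction as in Proposition \ref{lin}.

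Let $\sigma$ be the right side of \eqref{normal} minus the current form. It is closed, its pull-back to $B_\pi$ is zero, and $\sigma[v]=0$ at the points of $B_\pi$. Its radial primitive $\theta$ is $O(|u|)$, and vanishes where \eqref{normal} already holds. Choose $\chi(t)$ equal to $1$ near $0$ and to $0$ for $t\ge r$, with $|t\chi'(t)|\le\varepsilon$. Over the compact part of $B_\pi$ that remains to be treated,
\[
d\bigl(\chi(|u|)\theta\bigr)[v]=O(r+\varepsilon)\,|v|^2 .
\]
For $r$ and $\varepsilon$ small, adding this exact form achieves \eqref{normal} and preserves taming.

We now replace each connection by the unitary one with the same $(0,1)$-part. This changes neither $\jj$ nor $M$.

\emph{Step 2.} We smooth the potential $|u|^2$ locally. Let $G=\prod_aU(2)$ and $\nu=|\iota|^2$. Since $\nu=O(|u|^4)$, the function $|u|^2-2\nu$ is plurisubharmonic on a ball $|u|<2r$, and hence on its image in $Y_\pi$ \cite{FN}. Thus $|u|^2-\nu$ is continuous and strictly plurisubharmonic there. By Richberg's theorem \cite{Ri}, it is a uniform limit of smooth plurisubharmonic functions on this complex space. Average over $G$ and add $\nu$. For any $\varepsilon<r^2$ we obtain a smooth $G$-invariant function $\varphi$ with
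\[
\bigl|\varphi-|u|^2\bigr|<\varepsilon,\qquad dd^c\varphi\ge dd^c\nu .
\]

View $\varphi$ as a function on the chart of $M$. Then $dd^c\varphi$ is the sum of its vertical part and of the horizontal form $\langle\mu,F\rangle$. Here $F$ is the curvature, and $\mu(\xi)$ is a constant times the derivative at $t=0$ of $\varphi(e^{it\xi}y)$, for $\xi\in\operatorname{Lie}G$. This function of $t$ is convex, and is bounded by $5r^2$ on a fixed interval when $|u|<r$ and $|\xi|=1$. So $|\mu|\le Cr^2$. If $r$ is small enough, we conclude that on the chart
\begin{equation}\label{local}
(p^*\omega_\pi+dd^c\varphi)[v]\ge\kappa\|v\|^2 ,
\end{equation}
with $\kappa>0$ independent of $\varepsilon$.

\emph{Step 3.} We glue the potentials. Take finitely many open sets $O_j$, relatively compact in such charts. Take smooth functions $\eta_j$ with values in $[0,1]$ and compact support in $O_j$, such that the sets $\{\eta_j=1\}$ cover $S^nX$. By \eqref{levi}, we can fix $\tau>0$ so that \eqref{local} holds for $\varphi_j+\tau\eta_j$ with constant $\kappa/2$. Then take $\varepsilon<\tau/4$ and put
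\[
\psi_j=\varphi_j-|u_j|^2+\tau\eta_j .
\]
Let $\psi(x)$ be the regularised maximum of width $\varepsilon$ \cite[I.5.18]{De} of the $\psi_j(x)$ with $x\in O_j$. Near $\partial O_j$ the term $\psi_j$ plays no role, so $\psi$ is continuous. Put $\gamma=\omega'+dd^c\psi$ on $M\setminus E$.

In the chart centred at any given point, the functions $|u|^2-|u_j|^2$ are smooth by \eqref{split}. There $\gamma$ equals $p^*\omega_\pi$ plus $dd^c$ of the regularised maximum of the smooth functions $\psi_j+|u|^2$. So $\gamma$ extends to a smooth closed form on $M$. For a convex function $m$, the chain rule gives
\[
dd^cm(f_1,\dots,f_k)[v]\ge\sum_j\partial_jm\cdot dd^cf_j[v]
\]
on any almost-complex manifold. Hence $\gamma[v]\ge\frac\kappa2\|v\|^2$. The classes $[\gamma]$ and $\omega^{(n)}$ agree on $M\setminus E$, so they differ by a multiple of $\delta$. Both vanish on a curve contracted by $c$, so they are equal.

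\emph{Step 4.} The class $-\delta$ is ample on $\widetilde Y_\pi$. So on each chart it is represented by a closed form $\Theta_j$ that is positive on vertical vectors. Write $\Theta_j=\Theta_0+d\theta_j$ with $\Theta_0$ global, and put $\Theta=\Theta_0+d\sum\rho_j\theta_j$, where $(\rho_j)$ is a smooth partition of unity on $S^nX$.

If $v\ne0$ and $\|v\|=0$, then $v$ is vertical, and the $d\rho_j$ vanish on $v$ and $\jj v$. Thus $\Theta[v]=\sum\rho_j\Theta_j[v]>0$. By compactness of the unit sphere bundle, $\gamma+\lambda\Theta$ tames $\jj$ for all small $\lambda>0$.

Finally, by Proposition \ref{lin} any two linearised structures are joined by a path of linearised structures, also when $\omega$ varies. The manifolds $M$ then form a smooth bundle over $[0,1]$. Taming is an open condition, and the closed forms taming a given structure form a convex set. So the deformation class is constant along the path.
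\end{proof}

\section{Localisation of the two-point invariants}

We fix a class $A$ of genus $g<n$. The aim of this section is to write the invariant of Theorem \ref{thB} as a sum of terms attached to curves in $X$. Let $M_0\subset M$ be the set of subschemes supported at a single point.

\subsection{Spectral cycles}

For a stable map $f:\Sigma\to M$, let $Y_f\subset X$ be the union of the supports of the cycles $c(f(z))$, for $z\in\Sigma$. This compact set depends continuously on $f$ for the Hausdorff distance.

\begin{lemma}\label{lift}
Let $f$ be a $\jj$-holomorphic stable map whose class satisfies \eqref{beta}. The preimage of $c(f(\Sigma))$ in $X^n$ is the support of a positive integral combination $T_f$ of compact $\jj$-holomorphic curves, whose image in $S^nX$ is $n!\,(c\circ f)_*[\Sigma]$. The current $Z_f=\pr_{1*}T_f/(n-1)!$ is an integral cycle of class $A$.
\end{lemma}

\begin{proof}
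Work on a small disc in a component of $\Sigma$, mapped into a chart. The map $p\circ f$ is holomorphic, so the pull-backs of the $T_a$ are holomorphic bundles on the disc. In holomorphic frames, $f$ is given by a holomorphic map to $\widetilde Y_\pi$. The strata of $Y_\pi$ are algebraic and invariant under changes of frame. Hence $c\circ f$ has a constant stratum type $\pi_0$ outside a finite set. By Puiseux's theorem, it lifts locally to $X^n$ after a ramified base change.

So the unramified cover formed by the preimages of $c(f(z))$ compactifies to a curve with a holomorphic map to $X^n$. Give it the multiplicity $|\sg_{\pi_0}|$, and sum over the components on which $c\circ f$ is not constant. There is such a component because $A\neq0$. This defines $T_f$. The current $Z_f$ is swept out by the points of $c(f(z))$ with their multiplicities, so it is integral. Its class is $A$ by \eqref{beta}.
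\end{proof}

A \emph{$J$-cycle} is a positive integral combination of compact $J$-holomorphic curves in $X$. Let $\zz(J)$ be the set of connected subsets of $X$ which are supports of $J$-cycles of class $A$, with the Hausdorff distance.

\begin{proposition}\label{compact}
Let $\jj_k$ be linearised structures converging in $C^0$ to $J^{\oplus n}$. Let $f_k$ be $\jj_k$-holomorphic stable maps which satisfy \eqref{beta} and meet $M_0$. After passing to a subsequence:
\begin{enumerate}
\item[(i)] $T_{f_k}$ converges, weakly and with Hausdorff convergence of supports, to a positive integral combination $T$ of $J^{\oplus n}$-holomorphic curves;
\item[(ii)] $Z_{f_k}$ converges to a $J$-cycle $Z$ of class $A$, the support of $Z$ is connected, and $Y_{f_k}\to\supp Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
The structures are uniformly tamed and $T_{f_k}(\omega_n)=n!\,\omega\cdot A$, so the masses are bounded. By the Federer--Fleming theorem we may assume that $T_{f_k}\to T$ and $Z_{f_k}\to Z$, with $T$ and $Z$ integral. The monotonicity inequality \cite[Prop.~4.3.1]{Si} holds with uniform constants, so the supports of the $T_{f_k}$ converge to that of $T$.

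Let $\varpi$ be the fundamental form of a $J^{\oplus n}$-Hermitian metric. The mass of $T_{f_k}$ is $T_{f_k}(\varpi)+o(1)$. By lower semicontinuity the mass of $T$ is $T(\varpi)$, so its tangent planes are complex and positively oriented. A closed integral $2$-current with this property is a finite sum of pseudo-holomorphic curves \cite{RT,DSS}. This proves (i), and shows that $Z=\pr_{1*}T/(n-1)!$ is a $J$-cycle.

The sets $Y_{f_k}$ converge to $Y=\pr_1(\supp T)$, which is the union of $\supp Z$ and a finite set. Each $Y_{f_k}$ is connected. Indeed, the number of points of $c(f_k(z))$ in an open and closed part of $Y_{f_k}$ does not depend on $z$, and it equals $0$ or $n$ when $f_k(z)\in M_0$. Hence $Y$ is connected, and $Y=\supp Z$.
\end{proof}

The same argument with $n=1$ shows that $\zz(J)$ is compact. It also shows that $\zz(J')$ lies in any given neighbourhood of $\zz(J)$ when $J'$ is $C^0$-close enough to $J$. An open and closed subset $\uu\subset\zz(J)$ therefore has a \emph{continuation} $\uu'\subset\zz(J')$, consisting of the elements near $\uu$.

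\subsection{Local contributions}

We use the virtual classes of \cite{Pa}, through three standard properties. The contribution of a compact open part of a constrained moduli space depends only on a neighbourhood of that part. It is constant in families in which the part stays compact and open. It is the usual signed count when the part consists of transversally cut out maps without automorphisms.

Let $\uu\subset\zz(J)$ be open and closed, and let $\jj$ be linearised and close to $J^{\oplus n}$. The class $P(\alpha_0)$ comes from $H^*(M,M\setminus M_0)$. So the invariant of Theorem \ref{thB} is supported on the stable maps whose first marked point lies in $M_0$. By Proposition \ref{compact}, those for which $Y_f$ is near $\uu$ form an open and closed subset of this space. We denote its contribution by $I(J,\uu)$.

When $g=1$ and $k\ge1$, the image of a genus one stable map to $X$ of class $A/k$ belongs to $\zz(J)$. Let $\Psi_k(J,\uu)$ be the contribution to $N(A/k)$ of the maps with image in $\uu$. We put $\Psi_k=0$ if $k\nmid A$.

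\begin{proposition}\label{axioms}
The number $I(J,\uu)$ does not depend on $\jj$. Each $\Phi\in\{I,\Psi_1,\Psi_2,\dots\}$ has the following properties.
\begin{enumerate}
\item[(i)] \emph{Additivity:} $\Phi(J,\uu_1\sqcup\uu_2)=\Phi(J,\uu_1)+\Phi(J,\uu_2)$.
\item[(ii)] \emph{Stability:} $\Phi(J',\uu')=\Phi(J,\uu)$ for $J'$ close to $J$.
\item[(iii)] \emph{Locality:} let $U\subset X$ be an open set containing all members of $\uu$. Then $\Phi(J,\uu)$ depends only on the isomorphism class of $(U,J|_U,\uu)$, together with the classes $\alpha_i|_U$ and the preimage of $A$ in $H_2(U,\Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{lin}, two linearised structures close to $J^{\oplus n}$ are joined by a path of such structures. Along the path the moduli spaces are compact by Theorem \ref{thA}, and their splitting persists by Proposition \ref{compact}. This proves the first assertion and (ii) for $I$.

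For (iii), choose $U'\Subset U$ containing the members of $\uu$. The maps that contribute lie over $S^nU'$. If $(U,J|_U)$ is embedded in a second fourfold, Proposition \ref{lin} lets us use the same linearised structure near $\overline{U'}^{\,n}$ in both. Property (i) is clear. The proofs for $\Psi_k$ are the same, with $X$ in place of $M$.
\end{proof}

\section{Computation of the local contributions}

From now on $X$ is minimal. We compute $I$ near an integrable curve, and then reduce the general case to this one.

\subsection{Good almost-complex structures}

Put $d(\Gamma)=\frac12(\Gamma^2-K\cdot\Gamma)$. We call $J$ \emph{good} if every irreducible $J$-holomorphic curve $\Gamma$ satisfies $d(\Gamma)\ge0$, and if those with $d(\Gamma)=0$ are embedded and have an invertible normal Cauchy--Riemann operator $D_\Gamma$.

By the adjunction formula, the index of $\Gamma$ is at most $2d(\Gamma)$, with equality exactly when $\Gamma$ is embedded. So a generic perturbation of $J$ in an open set makes the condition hold for all curves meeting that set \cite{MS}. When $D_\Gamma$ is invertible, let $\sgn(J,\Gamma)=\pm1$ be given by the parity of the spectral flow from $D_\Gamma$ to a complex linear operator.

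Let $J$ be good. A curve with $d(\Gamma)\geq0$ and $\Gamma^2<0$ is an exceptional sphere, so all curves have $\Gamma^2\ge0$. For a $J$-cycle $\sum m_i\Gamma_i$ of class $A$ we have
\[
0=d(A)=\sum_i\Bigl(m_i\,d(\Gamma_i)+\tbinom{m_i}2\Gamma_i^2\Bigr)+\sum_{i<j}m_im_j\,\Gamma_i\cdot\Gamma_j ,
\]
and all terms are nonnegative. Hence each member of $\zz(J)$ is an embedded curve $C$ of genus $g$ with $d(C)=0$ and $A=m[C]$. We call $m$ the \emph{multiplicity} of $C$. It equals $1$ unless $g=1$. Curves with invertible normal operator are countable in number, so $\zz(J)$ has a basis of open and closed sets.

We shall use the following consequence of Allard's regularity theorem.
\begin{enumerate}
\item[$(*)$] Let $J_k\to J$ smoothly, and let $C_k$ be $J_k$-holomorphic curves converging in the Hausdorff sense to an embedded $J$-holomorphic curve $C$. If $[C_k]=[C]$, the convergence has multiplicity one. So the $C_k$ are eventually graphs of normal sections tending smoothly to $0$.
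\end{enumerate}
A curve in a tubular neighbourhood of $C$ has class $k[C]$ with $k\ge1$. By $(*)$ and the implicit function theorem, \emph{all members of $\zz(J)$ near $C$, other than $C$, have smaller multiplicity than $C$}. In particular, for $g\ge2$ the set $\zz(J)$ is finite, and $N(A)=\sum_C\sgn(J,C)$, see \cite[\S4]{IP1}.

\subsection{The integrable case}

For each $g$ fix a curve $C_0$ of genus $g$ and a line bundle $N_0$ of degree $g-1$ on it with $H^0(N_0)=H^1(N_0)=0$. If $g=1$, we take $N_0$ of infinite order.

Let $C\subset X$ be a connected embedded symplectic surface with $m[C]=A$. Identify a tubular neighbourhood $U$ of $C$ with a neighbourhood of the zero section of $N_0$, so that the fibres are tangent to the symplectic normal bundle, compatibly with orientations. The complex structure of $N_0$ is tame near $C$. After shrinking $U$, extend it to a tame structure $J_0$ on $X$ which is generic outside $\overline U$.

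This structure is good. Indeed, a compact curve in $N_0$ has class $k[C]$ and $d=\binom k2(g-1)$. If $d=0$, then $k=1$ or $g=1$. In both cases the bundles $N_0^j$, $1\le j\le k$, have no sections, so the curve is $C$. Thus $C$ is isolated in $\zz(J_0)$, and $\sgn(J_0,C)=1$.

\begin{proposition}\label{integrable}
If $[C]=A$, then $I(J_0,\{C\})=\prod_{i=0}^{n-g}(\alpha_i\cdot A)$.
\end{proposition}

\begin{proof}
By locality and multilinearity, we may replace each $\alpha_i|_U$ by the class of the fibre $F_i$ over a point $p_i\in C$. We must show that the contribution is then $1$.

\emph{Choice of the points.} Take $p_0$ not a Weierstrass point. Since $n>g$, the system $|np_0|$ is nonspecial and base-point free, of dimension $n-g$. Let $D$ be a reduced member not containing $p_0$. The restriction $H^0(\oo(D))\to H^0(\oo_D(D))$ has rank $n-g$. So we can choose $p_1,\dots,p_{n-g}\in D$ imposing independent conditions on $|np_0|$. Then $D$ is the only member containing these points.

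Let $\ell\subset S^nC$ be the pencil spanned by $np_0$ and $D$, and let $\phi:C\to\PP^1$ be the corresponding map of degree $n$. The line $\ell$ meets the diagonal in finitely many points. Near their preimages, linearise $J_0^{\oplus n}$ by means of holomorphic coordinates, with $e_{b,a}(u)=b_a+u$. Proposition \ref{lin} gives $\jj_k\to J_0^{\oplus n}$ which equal $J_0^{\oplus n}$, with this linearisation, over a fixed neighbourhood $W$ of $\ell$ in $S^nU$. Over $W$, the manifold $M$ is the usual Hilbert scheme of $U$.

\emph{The constrained maps.} Let $f_k$ be a genus zero stable map satisfying \eqref{beta}, with $Y_{f_k}$ near $C$. Suppose that its first marked point is concentrated at a point of $F_0$, and that its second marked point meets $F_1,\dots,F_{n-g}$. In Proposition \ref{compact} we then have $Z=C$ and $\supp T\subset C^n$.

Let $B$ be the image of $T/n!$ in $S^nC$. It is the limit of the projections to $S^nC$ of the cycles $(c\circ f_k)_*[\Sigma_k]$, so it is an effective integral cycle. It has degree $1$ for the class of the divisor $p_0+S^{n-1}C$, which is ample \cite[VII.2.2]{ACGH}. So it is irreducible and reduced. Its class is spherical, so it is contracted by the Abel--Jacobi map. Hence $B$ is a line in a complete linear system. It contains $np_0$ and a divisor through $p_1,\dots,p_{n-g}$. Therefore $B=\ell$.

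It follows that, for $k$ large, all the constrained maps lie over $W$. Then $T_{f_k}$ is itself $J_0^{\oplus n}$-holomorphic, and the same reasoning gives $(c\circ f_k)_*[\Sigma_k]=\ell$. So one component of $f_k$ is the line $\ell\subset S^nC\subset U^{[n]}$, and the others are contracted by $c$. The restriction of $E$ to $S^nC$ is the discriminant, so $E\cdot\ell=2n+2g-2$ by the Hurwitz formula. This is the value prescribed by \eqref{beta}. Since $E$ is negative on curves contracted by $c$, there are no other components. Thus there is exactly one constrained map $f$, and it has no automorphisms.

\emph{Transversality.} The tangent and normal bundles of $S^nC$ in $U^{[n]}$ give an exact sequence
\[
0\longrightarrow\phi_*\oo_C(2np_0)\longrightarrow f^*TM\longrightarrow\phi_*N_0\longrightarrow0 .
\]
Hence $H^1(f^*TM)=0$. As $H^0(N_0)=0$, the moduli space near $f$ is the manifold of two-pointed lines in $S^nC$. Its points are the pairs $(D_1,D_2)$ of distinct linearly equivalent divisors. The projection to $D_1$ is a submersion because $np_0$ is nonspecial.

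In coordinates $(z,w)$ with $C=\{w=0\}$ and $F_0=\{z=0\}$, the subschemes near $np_0$ have ideals $(G(z),\,w-H(z))$, with $G$ monic of degree $n$ and $\deg H<n$. The first constraint is $\{G=z^n\}$, and $S^nC=\{H=0\}$. So the first constraint cuts out the locus $D_1=np_0$ transversally. This locus is open in $|np_0|$. On it, the second constraint consists of $n-g$ independent hyperplanes. All orientations are complex, so the contribution is $1$.
\end{proof}

\subsection{Crossing the walls}

Let $m\ge1$, and let $\Phi$ be a linear combination of $I$ and the $\Psi_k$. We say that $\Phi$ \emph{vanishes below $m$} if $\Phi(J,\uu)=0$ whenever $J$ is good and all members of $\uu$ have multiplicity less than $m$. For $m=1$ this is automatic.

Suppose that this holds, that $J$ is good, and that $C\in\zz(J)$ has multiplicity $m$. Then $\Phi(J,\uu)$ is the same for all small open and closed neighbourhoods $\uu$ of $C$. We denote it by $\Phi(J,C)$. It depends on $J$ only through its germ along $C$.

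\begin{proposition}\label{sign}
If $\Phi$ vanishes below $m$, then $\Phi(J,C)=\sgn(J,C)\,\Phi(J_0,C)$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the space of tame structures for which $C$ is holomorphic, with the $C^\infty$ topology. It is convex in Cayley coordinates centred at a compatible member. Let $\mathcal T^*$ be the open subset where $D_C$ is invertible. Good structures are dense in $\mathcal T^*$. We show that $\sgn(J,C)\,\Phi(J,C)$ is constant on them.

\emph{Local constancy.} Fix $J_*\in\mathcal T^*$. By a generic perturbation in $X\setminus C$, choose a good $J_1$ which agrees with $J_*$ to infinite order along $C$. Choose a small open and closed neighbourhood $\uu$ of $C$ in $\zz(J_1)$. For a good $J\in\mathcal T$ close to $J_*$, put
\[
J'=J_1+(J-J_*)+\chi_r\,(J_*-J_1),
\]
where $\chi_r$ is a cut-off function at distance $r$ from $C$. The last term tends smoothly to $0$ with $r$. So $J'$ is close to $J_1$, and it equals $J$ near $C$. A small perturbation away from $C$ makes $J'$ good.

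By $(*)$ and the implicit function theorem, $C$ is the only member of multiplicity at least $m$ of the continuation $\uu'$. Therefore
\[
\Phi(J,C)=\Phi(J',C)=\Phi(J',\uu')=\Phi(J_1,\uu),
\]
which does not depend on $J$. Thus $\sgn\cdot\Phi$ extends to a locally constant function $h$ on $\mathcal T^*$.

\emph{The walls.} The zeroth order term of $D_C$ can be varied arbitrarily by changing the $1$-jet of $J$ along $C$. For $s\ne0$ in the kernel, these variations applied to $s$ span the cokernel, by unique continuation. By the Sard--Smale theorem, for a generic path $J_t$ in $\mathcal T$ the set of pairs $(t,\R s)$ with $D_ts=0$ is transversally cut out and has dimension $0$. So the path meets $\mathcal T\setminus\mathcal T^*$ at finitely many points, with one-dimensional kernel and transverse crossing.

Near such a point $J_w$, the set $\mathcal T^*$ has two components, distinguished by $\sgn$. It remains to show that $h$ takes the same value on both.

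Let $s$ span the kernel at $J_w$, and let $\zeta$ span the cokernel. Holomorphic graphs near $C$ are the zeros of a Kuranishi map $x\mapsto qx^2+O(x^3)$ of one real variable. Changing the $2$-jet of $J_w$ adds an arbitrary fibrewise quadratic term $R$ to the graph equation, and changes $q$ by $\langle R(s,s),\zeta\rangle$. So a small change gives $q\ne0$. A further perturbation, vanishing to infinite order along $C$, makes all curves other than $C$ satisfy the conditions for goodness. We make these changes along the whole path. They affect neither the operators nor $h$.

Now $\zz(J_w)$ is countable. Choose an open and closed neighbourhood $\uu$ of $C$ in it, contained in the set of curves in a tubular neighbourhood, in which $C$ is the only curve of class $[C]$. Deform $J_w$ out of $\mathcal T$, so as to add to the graph equation a constant term which pairs with $\zeta$ to give $\tau$. The Kuranishi equation becomes
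\[
qx^2+\tau+O\bigl(|x|^3+|\tau x|+\tau^2\bigr)=0 .
\]
For small $\tau$ with $q\tau>0$ it has no solution near $0$. For $q\tau<0$ it has two nondegenerate solutions $C_+$ and $C_-$, of opposite signs. Perturb the two structures so that they are good. By $(*)$, the continuations of $\uu$ contain no further member of multiplicity at least $m$. The first structure shows that $\Phi(J_w,\uu)=0$. The second, say $J'$, then gives
\[
\Phi(J',C_+)+\Phi(J',C_-)=0 .
\]
Move $C_\pm$ onto $C$ by diffeomorphisms close to the identity. The images of $J'$ are good members of $\mathcal T^*$ near $J_w$, on opposite sides of the wall. By the last identity, $h$ has the same value at both.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}

Put $\Pi=\prod_i(\alpha_i\cdot A)$ and let $J$ be good. The invariant to be computed is $I(J,\zz(J))$. By Propositions \ref{integrable} and \ref{sign}, every curve $C$ of multiplicity one contributes $\Pi\,\sgn(J,C)$. This proves the theorem for $g\ge2$.

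Let $g=1$. We construct $a_1,a_2,\dots$ inductively so that, for all $X$, $A$ and $\alpha_i$,
\[
\Phi_m=I-\Pi\sum_{k<m}a_k\Psi_k
\]
vanishes below $m$. Suppose that this holds for $m$, and let $C$ be a torus of multiplicity $m$.

The germ of $J_0$ along $C$ is that of the fixed bundle $N_0$, and $H^2(U,\Q)=\Q$. By locality and multilinearity, $\Phi_m(J_0,C)=\Pi\,a_m$ for a number $a_m$ depending only on $m$ and $n$. Proposition \ref{integrable} gives $a_1=1$. By Proposition \ref{sign},
\[
\Phi_m(J,C)=\Pi\,a_m\,\sgn(J,C).
\]

On the other hand, the image of a stable map of class $A/m$ has multiplicity divisible by $m$. So $\Psi_m$ vanishes below $m$. The only such map of genus one with image $C$ is the inclusion, so $\Psi_m(J,C)=\sgn(J,C)$.

An open and closed set whose members have multiplicity at most $m$ contains only finitely many of multiplicity $m$. By additivity, $\Phi_{m+1}=\Phi_m-\Pi a_m\Psi_m$ vanishes on it. This completes the induction. When $m$ exceeds the divisibility of $A$ we get $\Phi_m(J,\zz(J))=0$, which is the theorem. \qed

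\section{The Seiberg--Witten invariants of $X$}

In this section $X$ is minimal and $b^+>1$. We index $\mathrm{Spin}^c$ structures by classes $A$, with the canonical one as origin.

\subsection{Proof of Theorem \ref{thC}}

We use the following results of Taubes \cite{Ta}, together with the symmetry $\SW(K-A)=\pm\SW(A)$. We have $\SW(0)=1$. The invariant $\SW(A)$ vanishes unless $A^2=K\cdot A$, in which case it equals Taubes' Gromov invariant.

Ionel and Parker \cite[Theorem 4.5]{IP1} express the latter through Gromov--Witten invariants. For $A$ of genus $g$, put
\[
L(A)=N(A)\quad\text{if }g\ge2,\qquad L(A)=\sum_{k\mid A}\mu(k)\,N(A/k)\quad\text{if }g=1,
\]
where $\mu$ is the M\"obius function. For $A\ne0$ with $A^2=K\cdot A$, their formula reads
\begin{equation}\label{exp}
\SW(A)=\sum_{r\ge1}\frac1{r!}\sum_{A_1+\dots+A_r=A}L(A_1)\cdots L(A_r).
\end{equation}
The inner sum is over pairwise orthogonal nonzero classes with $A_i^2=K\cdot A_i\ge0$. Classes with $L\ne0$ have positive area, and only finitely many lie below any given area. So the sums are finite, and \eqref{exp} can be inverted by induction on the area. Hence $\SW$ determines $L$ and $N$, and by Theorem \ref{thB} it determines the two-point invariants.

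Conversely, \eqref{exp} shows that $\SW(A)\neq0$ implies $K\cdot A\ge0$. Applying this to $K-A$ gives $A^2=K\cdot A\le K^2$. So we only need \eqref{exp} when $A^2\le K^2$. Then every $A_i$ has genus at most $K^2+1<n$. Since $a_1=1$, Theorem \ref{thB} determines $N$ on all classes of genus less than $n$, by induction on the divisibility when $g=1$. This determines $\SW$. \qed

\medskip
As a consequence, the parameter $\lambda$ of Theorem \ref{thA} must tend to zero at least as fast as $1/n$.

\begin{corollary}
Suppose that $K$ is not torsion and that $n\ge K^2+2$. If a symplectic form of class $\omega^{(n)}-\lambda\delta$ is joined to the forms of Theorem \ref{thA} by a path of symplectic forms, then $\lambda<(K\cdot\omega)/n$.
\end{corollary}

\begin{proof}
Since $\SW(K)=\pm1$, formula \eqref{exp} provides a class $A$ of genus $g<n$ with $N(A)\ne0$ and $\omega\cdot A\le\omega\cdot K$. Take one of least area. By Theorem \ref{thB}, some class $\beta$ satisfying \eqref{beta} has a nonzero invariant. Its area $\omega\cdot A-\lambda(n+g-1)$ is therefore positive.
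\end{proof}

\subsection{Proof of Theorem \ref{thD}}

By \cite{Bu} there are fibred knots of genus two with pairwise distinct Alexander polynomials $\Delta_1,\Delta_2,\dots$. We normalise these as polynomials with constant term $1$. Let $X_j$ be obtained from a $K3$ surface by knot surgery along an elliptic fibre \cite{FS}. It is symplectic and homeomorphic to $K3$, hence minimal. Its canonical class is $4T$, with $T$ primitive and isotropic. Its Seiberg--Witten invariants are supported on the multiples of $T$, and $\sum_k\SW(kT)t^k=\Delta_j(t)$. Inverting \eqref{exp} gives
\begin{equation}\label{alex}
\sum_{k\ge1}L(kT)\,t^k=\log\Delta_j(t).
\end{equation}
The primitive isotropic vectors of the $K3$ lattice form a single orbit. So by \cite{G2} the manifolds $X_j^{[n]}$ have the same rational cohomology ring and cobordism class.

Suppose that infinitely many of them are deformation equivalent, and identify these with one manifold $M$. We show that each ingredient of Theorem \ref{thB} can take only finitely many positions in $H^*(M)$.

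\emph{The subspace $H^2(X_j)$.} Let $F(x)=\int_Mx^{2n}$ on $H^2(M,\C)=H^2(X_j,\C)\oplus\C\delta_j$. We have
\begin{equation}\label{top}
F(\alpha^{(n)}+t\delta_j)=c_0(\alpha^2)^n+c_2(\alpha^2)^{n-1}t^2+c_3(K\cdot\alpha)(\alpha^2)^{n-2}t^3+O(t^4),
\end{equation}
with nonzero constants $c_i$ depending only on $n$. Indeed, for dimension reasons the terms of degree $1$, $2$ and $3$ in $t$ are computed over the stratum of configurations with a single double point. There $E$ is the bundle $\PP(TX)$, with normal bundle $\oo(-2)$. The fibre integrals of $1$, $E$ and $E^2$ are $0$, $-2$ and $\pm4K$.

The irreducible cone $\{\alpha^{(n)}:\alpha^2=0\}$ has codimension two, and lies in the variety $\mathcal N=\{x:x^{n+1}=0\}$. We claim that it is a component of $\mathcal N$. If not, $\mathcal N$ contains an irreducible hypersurface $\{R=0\}$. As $F$ vanishes to order $n$ along $\mathcal N$, the power $R^n$ divides $F$. Setting $t=0$ shows that $R$ is quadratic, so $F$ is a scalar multiple of $R^n$. Since \eqref{top} has no linear term in $t$, neither has $R$. Then $F$ is even in $t$, which contradicts $K\ne0$.

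The variety $\mathcal N$ has finitely many components. After passing to an infinite subfamily, the subspace $V=H^2(X_j,\R)$ is therefore independent of $j$. Its intersection form is determined by $F$ and by its signature. The class $\delta_j$ spans the annihilator of the $(2n-1)$-th powers of elements of $V$, and \eqref{top} fixes it up to sign. We may assume that it is constant. Then \eqref{top} determines $K$, and hence $T$. The lattices $H^2(X_j,\Z)$ have the same covolume and lie in $V\cap H^2(M,\Z)$, so we may assume that they coincide too.

Fix an integral isotropic class $\alpha$ with $\alpha\cdot T\ne0$. The conditions \eqref{beta} for $A=kT$, and the insertion $Q(\alpha,\dots,\alpha)=(\alpha^{(n)})^{n-1}$, are now independent of $j$.

\emph{The class $P_j(\alpha)$.} Choose orthogonal classes $\eta_1,\eta_2,\eta_3\in V$ of square $2$. By the Nakajima basis \cite{G1}, $H^*(M)$ is an orthogonal sum of symmetrised tensor powers $H^*(X_j)^{\otimes l}$, indexed by the partitions of $n$, where $l$ is the number of parts. The class $\eta^{(n)}$ acts as a derivation, by $k\eta$ on the factor attached to a part $k$. The Poincar\'e form is a positive multiple of $(-1)^{n-l}$ times the product form.

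In particular each $\eta_i^{(n)}$ satisfies the hard Lefschetz theorem. Let $w$ be the product of the three corresponding Weyl elements. It is defined by the graded ring $H^*(M)$ and the $\eta_i$ alone, so it is independent of $j$. On each factor $H^*(X_j)$, it exchanges $H^0$ and $H^4$ with positive coefficients, changes the signs of the $\eta_i$, and fixes their negative definite orthogonal complement in $H^2$. So $\int x\cdot wx$ is positive definite on $H^0\oplus H^4$ and negative definite on $H^2$.

In the middle degree of $M$, the number of factors from $H^2$ has the parity of $l$. Hence $(-1)^n\int_Mx\cdot wx$ is positive definite on $H^{2n}(M,\R)$. The integral classes $P_j(\alpha)$ lie in the summands of the one-part partition, and all have the same norm for this form. So they take finitely many values.

Therefore two indices $j\ne j'$ give the same invariants $\langle P(\alpha),Q(\alpha,\dots,\alpha)\rangle_{kT}$ for all $k$. By Theorem \ref{thB} and \eqref{alex}, $\Delta_j=\Delta_{j'}$, which is a contradiction. Each deformation class thus contains only finitely many of the $X_j^{[n]}$. \qed

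\end{document}
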